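\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\scy}{\mathsf{sc}}
\newcommand{\tri}{\mathsf{tr}}
\newcommand{\supp}{\mathsf{supp}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}

\title{Counting Plane Spanning Cycles:\\ Floors, Supports, and Random Plane Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a set of $N$ points in the plane has $O(15.93^N)$ crossing-free straight-edge spanning cycles (simple polygonizations). The best earlier bound known to us is $O(49.585^N)$. We also prove that the number of these cycles is at most $O(1.632^N)$ times the number of triangulations of the same set, improving the factor $O(1.8181^N)$ of Sharir, Sheffer, and Welzl. For the first bound, we describe a polygon by at most half of its edges and less than one further bit per point, and we count these descriptions by a comparison with a random plane graph. For the second, we combine Kasteleyn's technique with Harris's inequality.
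\end{abstract}

\section{Introduction}

Let $S$ be a set of $N$ points in the plane, no three of them collinear. A \emph{plane graph} on $S$ has vertex set $S$ and pairwise non-crossing straight edges, and a \emph{triangulation} is a maximal plane graph. We write $\scy(S)$ for the number of plane spanning cycles of $S$ and $\tri(S)$ for its number of triangulations. Their maxima over all sets of $N$ points are $\scy(N)$ and $\tri(N)$.

The study of $\scy(N)$ goes back to Newborn and Moser \cite{NM80}, and Ajtai et al.\ \cite{ACNS82} showed that it grows only exponentially. Garc\'ia, Noy, and Tejel \cite{GNT00} constructed sets with $\Omega(4.642^N)$ spanning cycles. The recent upper bounds all count cycles inside triangulations. Building on \cite{BKKSS07,DSST13}, Sharir, Sheffer, and Welzl \cite{SSW13} obtained $\scy(S)=O(1.8181^N)\cdot\tri(S)$. With the bound $\tri(N)<30^N$ of \cite{SS11}, this gave $\scy(N)=O(54.543^N)$. Gabrielsson, Sheffer, and Sober\'on \cite{GSS26} recently proved $\tri(N)=O((300/11)^N)$, which lowers the base to $49.585$.

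We improve both the ratio and the absolute bound. Theorems \ref{th:ratio} and \ref{th:main} state that every set $S$ of $N$ points satisfies
\[
\scy(S)=O(1.632^N)\cdot\tri(S)\qquad\text{and}\qquad \scy(S)\le 2\cdot 15.93^N .
\]

The second bound uses no estimate of $\tri(N)$. Call an edge of a polygon a \emph{floor edge} if the interior lies directly above it. Up to a reflection, at most half of the edges are floor edges, and we show that they determine the polygon up to $1.84^N$ possibilities. We then compare the number of possible floors with the weighted sum $\sum_G\lambda^{|G|}$ over all plane graphs, for a small $\lambda$, and bound this sum by an induction that treats all $\lambda\le1$ at once.

Several ingredients come from earlier work. Section \ref{sec:ratio} follows the framework of \cite{SSW13}, with a stronger estimate of supports. The constant $1.84$ is due to Stoimenow \cite{St07}. Vertical decompositions were used for counting by Sharir and Welzl \cite{SW06}, and induction through isolated vertices by Sharir and Sheffer \cite{SS13}. Our grouping of graphs in Section \ref{ssec:deg} is modelled on the \emph{clans} of \cite{GSS26}, which toggle the three sides of a triangle around a vertex, and on the flip trees of \cite{SS11}. Ma et al.\ \cite{MSTW26} also use weighted sums over plane graphs. Controlling such a sum through its logarithmic derivative is the idea of the occupancy method \cite{DJPR17}.

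It is conjectured in \cite{SSW13} that $\scy(S)<\tri(S)$ for all sufficiently large $S$. We do not settle this conjecture, and the growth rate of $\scy(N)$ also remains undetermined.

Section \ref{sec:pre} contains preliminaries, including the reduction to floors. Section \ref{sec:first} deduces a quick bound of $O(30.56^N)$. Section \ref{sec:ratio} treats the ratio, and Section \ref{sec:improved}, which is independent of it, proves the bound $O(15.93^N)$.

\section{Preliminaries}\label{sec:pre}

A small perturbation does not change the plane graphs on $S$. We may therefore assume that no four points are cocircular and that the segments they span are non-vertical and pairwise non-parallel. A \emph{left edge} of a vertex is an edge that leaves it to the left, and similarly for a \emph{right edge}. The number of edges of $G$ is $|G|$. Logarithms are natural. Throughout,
\[
\tau=1.84,\qquad\text{so that}\qquad \tau^{-1}+\tau^{-2}+\tau^{-3}<1 .
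\]

\subsection{Visibility}

Let $H$ be a plane graph and let $v$ be a further point. A vertex $w$ of $H$ is \emph{visible} (from $v$) if $vw$ crosses no edge of $H$.

\begin{lemma}\label{le:empty}
Let $\Delta$ be a triangle with apex $v$ whose two sides at $v$ are contained in segments from $v$ to visible vertices. If the interior of $\Delta$ contains no visible vertex, then it meets no vertex or edge of $H$.
\end{lemma}
\begin{proof}
Let $\ell$ be the line through the third side. If an edge meets the interior of $\Delta$, follow it in a direction in which the distance from $\ell$ does not decrease. It cannot leave through the sides at $v$, so it ends inside $\Delta$. Hence, if $H$ meets the interior, there is an interior vertex $q$ farthest from $\ell$. An edge crossing $vq$ would lead in the same way to a farther one, so $q$ is visible.
\end{proof}

\subsection{Smoothings}

Consider a multigraph embedded in the plane, with all degrees equal to $2$ or $4$. A \emph{smoothing} splits every vertex of degree $4$ into two vertices of degree $2$, in one of the two ways that pair consecutive edges. The result is a family of disjoint closed curves. The next lemma is essentially Stoimenow's bound on determinants of link diagrams \cite{St07}. We include the short proof.

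\begin{lemma}\label{le:smooth}
If there are $k$ vertices of degree $4$, then at most $\tau^k$ smoothings consist of a single curve.
\end{lemma}
\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. We may assume that the graph is connected, and we suppress the vertices of degree $2$. If there is a loop, its ends are consecutive at its vertex, by parity. One of the two choices there splits off a curve, so the count is at most $\tau^{k-1}$.

Otherwise, there are $2k$ edges and $k+2$ faces, so some face has $j\le3$ corners, at distinct vertices $v_1,\dots,v_j$. If we pair the two edges of the face at every $v_i$, its boundary splits off. Classify the other smoothings by the first $v_i$ at which we do not. This fixes the choices at $i$ vertices, so the count is at most $\sum_{i=1}^j\tau^{k-i}\le\tau^k$.
\end{proof}

\subsection{Spanning cycles and monotone paths}

A \emph{path system} is a plane graph on $S$ in which each vertex has at most one left edge and at most one right edge. Its components are isolated points and $x$-monotone paths, which we call \emph{chains}. Let $k(B)$ be the number of vertices of degree $1$ in a path system $B$.

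The floor edges of a spanning cycle $C$ form its \emph{floor}, and the other edges form its \emph{ceiling}. Going up a generic vertical line, we meet floor and ceiling edges alternately, starting with the floor and ending with the ceiling. A vertex with one edge on each side has two edges of the same kind, and any other vertex has one of each kind. Thus the floor and the ceiling are path systems, and their chains have the same endpoints.

\begin{lemma}\label{le:floor}
A path system $B$ is the floor of at most $\tau^{k(B)}$ spanning cycles.
\end{lemma}
\begin{proof}
From every endpoint of a chain of $B$, draw vertical rays up and down, stopping at the first chain that they hit. These rays and the chains cut the plane into cells. Call a cell \emph{grounded} if it is bounded from below by a chain. Its left side and its right side each contain exactly one endpoint of a chain, and we join these two points by a curve through the cell. These curves and the chains form a plane multigraph $\Gamma$, which depends only on $B$.

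Consider a left endpoint $v$; right endpoints are symmetric. There are three cells around $v$: an upper and a lower one on its right, and one on its left. If some chain passes below $v$, then all three are grounded and $v$ has degree $4$ in $\Gamma$, with cyclic order chain, upper, left, lower. Otherwise only the upper cell is grounded, and $v$ has degree $2$.

Let $C$ have floor $B$. By alternation, exactly one ceiling chain traverses each grounded cell, and none enters any other cell. At a vertex $v$ of degree $4$ as above, the ceiling chain that starts at $v$ enters the upper or the lower cell, and the one coming from the left cell continues into the other. This defines a smoothing of $\Gamma$. Its curves follow, in turn, a chain of $B$ and the sequence of cells of a ceiling chain. Since $C$ is connected, there is only one curve.

The smoothing determines the endpoints and the cells of each ceiling chain. The inner vertices of that chain are exactly the isolated points of $B$ in these cells, taken from left to right. So the smoothing determines $C$, and Lemma \ref{le:smooth} applies.
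\end{proof}

The same holds for ceilings. Since the floor or the ceiling has at most $N/2$ edges,
\begin{equation}\label{eq:half}
\scy(S)\le 2\sum_{B:\ |B|\le N/2}\tau^{k(B)},
\end{equation}
where $B$ ranges over path systems.

\section{A first bound}\label{sec:first}

Inequality \eqref{eq:half} already gives a large improvement when combined with the following result of Sharir and Welzl \cite[Theorem 4.4]{SW06}. If each of $n$ points is designated as a left or a right endpoint, then $O(5.38^n)$ plane perfect matchings respect the designations.

\begin{theorem}
$\scy(N)=O(30.56^N)$.
\end{theorem}
\begin{proof}
Prescribe, for each point, whether it has a left edge and whether it has a right edge in $B$. The sum of $\tau^{k(B)}$ over all such patterns is $(2+2\tau)^N=5.68^N$. Given a pattern, discard the isolated points and replace each point of degree $2$ by two nearby points, the left one taking the left edge. The path systems in \eqref{eq:half} with this pattern become distinct plane perfect matchings on at most $N$ designated points. Finally, $5.68\cdot5.38<30.56$.
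\end{proof}

\section{Spanning cycles and triangulations}\label{sec:ratio}

The \emph{support} $\supp(C)$ of a spanning cycle is the number of triangulations that contain it. As in \cite{SSW13}, we start from the identity
\begin{equation}\label{eq:supp}
\scy(S)=\sum_T\ \sum_{C\subseteq T}\frac1{\supp(C)}
\end{equation}
and bound the inner sum for a fixed triangulation $T$. We use two notions from that paper. Three edges at an interior vertex $v$ form a \emph{valid triple} if $v$ lies in the triangle spanned by their other ends. An edge is \emph{separable} at $v$ if it belongs to every valid triple at $v$, that is, if its removal leaves a reflex angle at $v$.

Every edge at $v$ is in a valid triple, together with the two edges on either side of its extension beyond $v$. Hence a vertex of degree at least $4$ has at most two separable edges. No edge is separable at both ends, since a quadrilateral has at most one reflex angle.

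We let each vertex $v$ \emph{own} a set $O_v$ of edges at $v$. An interior vertex of degree at least $4$ owns its separable edges, and one of degree $3$ owns nothing. A hull vertex owns the hull edge that leaves it counterclockwise, and also a dummy edge that no cycle or matching uses. The sets $O_v$ are disjoint, and there are $3N-3$ edges, dummies included. Define
\[
\bigl(\varphi_v(0),\dots,\varphi_v(|O_v|)\bigr)=(1),\quad(4/3,\,1),\quad(2,\,1,\,2/3)
\qquad\text{for } |O_v|=0,1,2,\text{ respectively.}
\]

\begin{lemma}\label{le:support}
Every spanning cycle $C\subseteq T$ satisfies $1/\supp(C)\le 8\cdot2^{-N}\prod_v\varphi_v(|C\cap O_v|)$.
\end{lemma}
\begin{proof}
Let $h$ be the number of hull edges, and let $h_C$ of them belong to $C$. Then $T\setminus C$ has $I=2(N-h)-3+h_C$ interior edges. Form a random graph $D$ from $C$ and the hull edges by adding each of these $I$ edges independently with probability $1/2$.

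Suppose that no interior vertex has a reflex angle in $D$, so that all bounded faces are convex. Each such face has a vertex that meets none of the diagonals of $T$ in the face. Triangulating the face by the fan from that vertex, we get a triangulation $T'\supseteq C$ with $T'\cap T=D$. Different graphs $D$ thus give different triangulations.

Let $P_v$ be the probability that $v$ has no reflex angle in $D$. These events are increasing, so they are positively correlated by Harris's inequality \cite{Ha60}. Therefore $\supp(C)\ge2^I\prod_vP_v$, over the interior vertices. The product of the factors $\varphi_v$ over the hull vertices is $2^{h-h_C}$. So it suffices to show, for interior $v$, that
\[
P_v\ge \frac1{2\varphi_v(j)},\qquad\text{where } j=|C\cap O_v| .
\]

Let $e,f$ be the edges of $C$ at $v$. If a third edge completes them to a valid triple, then $P_v\ge1/2$, which suffices for $j\le1$. If $j=2$, every valid triple contains $e$ and $f$. Then each of the other edges, of which there are at least two, completes them, and $P_v\ge3/4$.

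Suppose that no edge completes them. Then neither $e$ nor $f$ is separable, so $j=0$. Cross the reflex angle of $C$ from $e$ to $f$. No edge lies between the extensions of $f$ and $e$. Let $g_1$ be the last edge before these extensions and $g_2$ the first edge after them. Their angle is less than $\pi$, so they differ from $e$ and $f$, and $v$ has no reflex angle if both are in $D$. If $g_2$ is not separable, then the edge after it is at an angle less than $\pi$ from $g_1$, so it is not $f$ and it can replace $g_2$. The same holds for $g_1$. Hence $P_v$ is at least $1/4$, $3/8$, or $1/2$ when two, one, or none of $g_1,g_2$ are separable. As $v$ has degree at least $4$, it owns these separable edges, and the claim follows.
\end{proof}

Kasteleyn's theorem and Hadamard's inequality give the following estimate \cite[Section 3]{SSW13}. In a planar graph with $N$ vertices and edge weights $y_e\ge0$, the sum of $\prod_{e\in M}y_e$ over all perfect matchings $M$ is at most $(\frac2N\sum_ey_e^2)^{N/4}$. Since $\log X\le\log c-1+X/c$ for every $c>0$, we obtain
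\begin{equation}\label{eq:kast}
\log\sum_M\prod_{e\in M}y_e\le\frac N4(\log c-1)+\frac1{2c}\sum_ey_e^2 .
\end{equation}
This remains true when dummy edges are included in the last sum.

\begin{theorem}\label{th:ratio}
Every set $S$ of $N$ points satisfies $\scy(S)=O(1.632^N)\cdot\tri(S)$.
\end{theorem}
\begin{proof}
Assume first that $N$ is even, so that each $C\subseteq T$ is a union of disjoint perfect matchings $M_1,M_2$. Fix $M_1$, and put $j_v=|M_1\cap O_v|\in\{0,1\}$. Give the edges of $O_v\setminus M_1$ the weight $\varphi_v(j_v+1)/\varphi_v(j_v)$, and give unowned edges the weight $1$. There are at most $5N/2$ edges outside $M_1$, so \eqref{eq:kast} with $c=12/5$ yields
\[
\log\sum_{M_2}\prod_v\varphi_v(|(M_1\cup M_2)\cap O_v|)\le A_2N+\sum_va_v(j_v),
\qquad A_2=\frac{\log2.4-1}4+\frac{25}{48}.
\]
Here $a_v(0)=0$ if $O_v$ is empty, and otherwise
\[
\bigl(a_v(0),a_v(1)\bigr)=
\begin{cases}
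\bigl(\log\frac43-\frac{35}{384},\ 0\bigr) & \text{if } |O_v|=1,\\[2pt]
\bigl(\log2-\frac5{16},\ -\frac{25}{216}\bigr) & \text{if } |O_v|=2.
\end{cases}
\]

To sum over $M_1$, give the edges of $O_v$ the weight $y_v=\exp(a_v(1)-a_v(0))$, and apply \eqref{eq:kast} with $c=7/2$:
\[
\log\sum_{M_1}\exp\Bigl(\sum_va_v(j_v)\Bigr)\le A_1N+\sum_v\Bigl(a_v(0)-\frac{|O_v|(1-y_v^2)}7\Bigr),
\qquad A_1=\frac{\log3.5-1}4+\frac37 .
\]
The term of $v$ is $0$, less than $0.1966$, or less than $0.2009$ when $|O_v|=0$, $1$, or $2$, respectively. Moreover, $A_1+A_2+0.2009-\log2<0.4893$. By Lemma \ref{le:support}, the inner sum in \eqref{eq:supp} is at most $8\exp(0.4893N)$.

If $N$ is odd, we count separately the cycles through each edge of $T$. Subdivide that edge, letting its owner, if any, keep the adjacent half. The computation then applies with $N+1$ vertices, and we lose a factor $O(N)$ in total. Since $0.4893<\log1.632$, the theorem follows.
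\end{proof}

\section{An improved bound}\label{sec:improved}

Enclose $S$ in a triangle $o_1o_2o_3$, keeping the position generic. We take $o_1$ to the left of all points of $S$, then $o_2$ to the right of all of them, and $o_3$ to the right of $o_2$. For $R\subseteq S$, let $\G(R)$ be the set of plane graphs on $R\cup\{o_1,o_2,o_3\}$ that use no side of the triangle, and put
\[
Z_R(\lambda)=\sum_{G\in\G(R)}\lambda^{|G|},\qquad u=\frac{\lambda}{1+\lambda}.
\]
The \emph{random graph} $G\in\G(R)$ has probability $\lambda^{|G|}/Z_R(\lambda)$. Edges at a common vertex never cross. Hence, given $H=G-v$, the point $v$ is joined to each visible vertex independently with probability $u$. Also,
\begin{equation}\label{eq:basic}
\Pr(\deg v=0)=\frac{Z_{R\setminus\{v\}}(\lambda)}{Z_R(\lambda)},\qquad
\sum_{v\in R}\E\deg v\le2\,\E|G|=2\lambda\frac{d}{d\lambda}\log Z_R(\lambda).
\end{equation}

Subsection \ref{ssec:relax} bounds $\scy(S)$ in terms of $Z_S$. Subsection \ref{ssec:deg} shows that a vertex of small expected degree is often isolated, and Subsection \ref{ssec:avg} bounds the average degree for $\lambda=1$. Subsection \ref{ssec:int} puts the three together.

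\subsection{From path systems to arbitrary plane graphs}\label{ssec:relax}

\begin{lemma}\label{le:relax}
Let $\lambda>0$, and put $\xi=2\log(1+\lambda)$, $\beta=\frac2\tau\log(1+\tau\xi)$, and $\alpha=(2+2\tau)/e$. Then the sum of $\beta^{|B|}\tau^{k(B)}$ over all path systems $B$ is at most $\alpha^NZ_S(\lambda)$.
\end{lemma}
\begin{proof}
We remove the degree constraints one vertex at a time. For $0\le i\le N$, call the $i$ leftmost points of $S$ \emph{free}. Let $Y_i$ be the total weight of the plane graphs on $S$ in which each non-free point has at most one left edge and at most one right edge. The weight of a graph is a product: an edge with zero, one, or two free endpoints contributes $\beta$, $\xi$, or $\lambda$, respectively, and a non-free point of degree $1$ contributes $\tau$. Then $Y_0$ is the sum in the lemma and $Y_N\le Z_S(\lambda)$. It suffices to show that $Y_{i-1}\le\alpha Y_i$.

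Let $v$ be the $i$th point, and fix the graph $H$ of the edges not incident to $v$. Let $a$ be the number of visible points to the left of $v$. To the right, $v$ can be joined to those visible points $w$ that have no left edge in $H$. Such an edge multiplies the contribution of $w$ by a factor $\theta_w\in\{\tau,1/\tau\}$. Put $y=a\xi$ and $y'=\beta\sum_w\theta_w$. Up to a common factor, the extensions of $H$ contribute
\[
1+\tau(y+y')+yy'\quad\text{to } Y_{i-1},\qquad\qquad
(1+\lambda)^a\prod_w(1+\xi\theta_w)\quad\text{to } Y_i .
\]

Let $m=(y+y')/2$. By concavity, $\log(1+\xi\theta)\ge\beta\theta/2$ for $0\le\theta\le\tau$, so the second contribution is at least $e^m$. The first is at most $1+2\tau m+m^2$. This polynomial has two negative roots, so its logarithm is concave for $m\ge0$. At $m=1$ the logarithm has value $\log(2+2\tau)$ and derivative $1$. Hence $1+2\tau m+m^2\le\alpha e^m$.
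\end{proof}

\subsection{A degree-sensitive bound}\label{ssec:deg}

Jensen's inequality alone bounds $\Pr(\deg v=0)$ from below in terms of $\E\deg v$. We get a better bound by showing that the number of visible vertices must fluctuate. We first describe the fluctuations abstractly.

Take a rooted tree, possibly empty, with at most two children per node. \emph{Close} each node independently with probability $u$, and let $X$ count the nodes whose path to the root, both ends included, has no closed node. Put
\[
W=\E(1+\lambda)^X,\qquad \rho=\E\bigl[X(1+\lambda)^X\bigr]/W .
\]

\begin{lemma}\label{le:tree}
If $0<\lambda\le1$, then $\log W\le u\rho+u/6$.
\end{lemma}
\begin{proof}
Put $\psi=(\log W)/u-\rho$ and $\kappa=1/2-u/8$, and note that $u\le1/2$. We prove by induction that
\[
W\psi\le\kappa(W-1)\qquad\text{and}\qquad\psi\le1/6 .
\]
The empty tree has $W=1$ and $\psi=0$. Otherwise, let the indices $1,2$ refer to the two subtrees of the root, and put $s=\sqrt{W_1W_2}\ge1$. Conditioning on the root gives $W=u+s^2$ and $W\rho=s^2(1+\rho_1+\rho_2)$. With $\eta(z)=(1+z)\log(1+z)-z$, it follows that
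\[
W\psi=\frac{s^2}u\,\eta\Bigl(\frac u{s^2}\Bigr)+1+2\log s-s^2+s^2(\psi_1+\psi_2).
\]

For $0\le z\le1/2$ we have $\eta(z)\le z^2/2-z^3/6+z^4/12\le z^2/2-z^3/8$. So the first term is at most $u/(2s^2)-u^2/(8s^4)$, and this is at most $\kappa u/s$ because $u(1-s^{-3})\le4(1-s^{-1})$. Next, $2\log s\le s-1/s$. By induction, the last term is at most $\kappa(2s^2-W_1-W_2)\le2\kappa(s^2-s)$. Altogether,
\begin{equation}\label{eq:psi}
W\psi\le\frac{\kappa u}s+1-\frac1s-(1-2\kappa)(s^2-s).
\end{equation}
The right side is at most $\kappa u+\kappa(s^2-1)=\kappa(W-1)$, since $1/s\le1+(1-\kappa)(s-1)$. This is the first claim.

For the second, subtract the right side of \eqref{eq:psi} from $W/6$ and multiply by $6s$. Using $u^2\ge u-1/4$, the result is at least
\[
s^3-6s+\tfrac{93}{16}+u\Bigl(s-\tfrac94+\tfrac32s^2(s-1)\Bigr),
\]
which is linear in $u$. At $u=0$ it is at least $\frac{93}{16}-4\sqrt2>0$. At $u=1/2$, with $s=1+y$, it equals $\frac3{16}-\frac74y+\frac92y^2+\frac74y^3$. This is positive, as the quadratic part has negative discriminant.
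\end{proof}

\begin{lemma}\label{le:deg}
Let $0<\lambda\le1$ and $\delta(\lambda)=3\log(1+\lambda)-\frac52u$. For every $v\in R$,
\[
\log Z_R(\lambda)-\log Z_{R\setminus\{v\}}(\lambda)\le\E\deg v+\delta(\lambda).
\]
\end{lemma}
\begin{proof}
We partition $\G(R\setminus\{v\})$ into classes on which the visible vertices behave as in Lemma \ref{le:tree}.

\smallskip\noindent\emph{Gates.}
Let $H\in\G(R\setminus\{v\})$, and let $V$ be its set of visible vertices. Extending $H$ to a triangulation shows that $v$ lies in the convex hull of $V$. Let $\Delta$ be the triangle that contains $v$ in the Delaunay triangulation of $V$. Thus $\Delta$ is the unique triangle spanned by $V$ that contains $v$ and has no point of $V$ inside its circumcircle.

We examine segments recursively, starting with the three sides of $\Delta$. An examined segment $e_j=ab$ has a \emph{history} $e_1,\dots,e_j$, where $e_1$ is a side of $\Delta$, and each $e_i$ with $i<j$ has an \emph{apex} $w_i$. The \emph{sector} of $e_j$ is the open convex angle $avb$. Let $U(e_j)$ be the set of vertices in this sector that are visible in $H\setminus\{e_1,\dots,e_j\}$. We call $e_j$ a \emph{gate} if $U(e_j)$ is nonempty and each of its points
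\begin{itemize}
\item[(i)] lies outside the circumcircle of $\Delta$, and
\item[(ii)] is farther than $w_i$ from the line through $e_i$, for every $i<j$.
\end{itemize}
The apex $w_j$ of a gate is the point of $U(e_j)$ closest to the line through $e_j$. We then examine its two children $aw_j$ and $w_jb$. The sectors contain fewer vertices at each step, so the process ends, and the gates form three trees with at most two children per node.

We claim that, for every examined $e_j=ab$, the interior of the triangle $vab$ is disjoint from $H\setminus\{e_1,\dots,e_{j-1}\}$. For $j=1$ this follows from Lemma \ref{le:empty}, as $\Delta$ contains no visible vertex in its interior. Suppose that the claim holds for a gate $ab$. Then $U(ab)$ lies beyond $ab$, and the choice of $w_j$ shows that no point of $U(ab)$ lies inside $vaw_j$ or $vw_jb$. Lemma \ref{le:empty}, applied to $H\setminus\{e_1,\dots,e_j\}$, gives the claim for the children.

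Since $e_j$ also lies beyond $e_1,\dots,e_{j-1}$, it crosses no edge of $H$. A gate is not a side of $o_1o_2o_3$, because there is a vertex beyond it. So any gate can be added to $H$ if it is absent.

If an examined segment $e_j$ is not in $H$ and $U(e_j)$ is nonempty, then $e_j$ is a gate. Indeed, $U(e_j)$ is then contained in $V$ if $j=1$, and in $U(e_{j-1})\setminus\{w_{j-1}\}$ otherwise. Following a visible vertex down through the sectors that contain it, we conclude that $V$ consists of the corners of $\Delta$ and of the apexes of those gates whose history has no edge in $H$. These points are all distinct.

\smallskip\noindent\emph{Classes.}
Adding a gate $e_j$ to $H$, or deleting it, changes neither $\Delta$, nor the gates, nor their apexes. To see this, note that the sets $V$ and $U(e_i)$, for $i<j$, can only gain or lose points of $U(e_j)$. These points are not corners of $\Delta$ or apexes $w_i$ with $i<j$, and they satisfy (i) and (ii). So $\Delta$ is unchanged, and each $e_i$ with $i<j$ remains a gate with the same apex. The sets $U$ of $e_j$ and of its descendants ignore $e_j$ by definition. All other examined segments have sectors disjoint from $e_j$.

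Thus $\G(R\setminus\{v\})$ splits into classes. The graphs in a class have the same gates, agree outside them, and contain all possible subsets of them.

\smallskip\noindent\emph{The estimate.}
Condition on $G-v$ lying in a given class. If the graphs $H$ of the class are weighted by $\lambda^{|H|}$, each gate is present independently with probability $u$. Call the present gates closed. Then $|V|=3+X_1+X_2+X_3$, where the indices refer to the three trees, and the ways of joining $v$ to $H$ have total weight $(1+\lambda)^{|V|}$. Therefore
\[
\Pr(\deg v=0\mid\text{class})=\frac1{(1+\lambda)^3W_1W_2W_3},\qquad
\E(\deg v\mid\text{class})=u(3+\rho_1+\rho_2+\rho_3).
\]
By Lemma \ref{le:tree}, the probability is at least $\exp(-\E(\deg v\mid\text{class})-\delta(\lambda))$. Averaging over the classes, Jensen's inequality and \eqref{eq:basic} complete the proof.
\end{proof}

\subsection{The average degree}\label{ssec:avg}

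Euler's formula bounds the average degree by about $6$. For a uniformly random plane graph we can do better.

\begin{lemma}\label{le:avg}
If $\lambda=1$, then $\sum_{v\in R}\E\deg v\le4|R|$.
\end{lemma}
\begin{proof}
Let $n=|R|\ge1$. Let $\nu^-$ and $\nu^+$ count the points of $R$ with no left edge and with no right edge in $G$, respectively. Each vertex $p$ has two \emph{walls}, which are the vertical rays from $p$, stopped at the first edge of $G$ that they hit. A wall of $p$ that hits a right edge of $v\in R$ pays one unit to $v$. It pays a second unit if $p\in R$ and $p$ has no left edge. Only $o_2$ and the points of $R$ other than the leftmost one can pay, so the total payment is at most $2n+2\nu^-$.

Fix $v\in R$ and $H=G-v$. Suppose that $k$ visible vertices lie to the right of $v$. Order them by the slopes of their segments to $v$, and arrange them in a Cartesian tree: the root is the leftmost one, and its two subtrees are built recursively from the vertices of smaller slope and of larger slope. Let $s_q$ be the size of the subtree rooted at $q$.

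Let $q$ be a child of $p$, and let $w$ be in the subtree of $q$. Then $w$, and every visible vertex between $p$ and $w$ in the order, lies to the right of $p$. By Lemma \ref{le:empty}, $H$ misses the interior of the triangle bounded by $vp$, $vw$, and the vertical line through $p$. So if $vw\in G$, the wall of $p$ on the side of $q$ hits an edge at $v$. This wall therefore pays $v$ with probability at least $1-2^{-s_q}$.

If $p$ has two children, then $p\in R$, and the empty triangles on both sides of $vp$ show that $p$ has no left edge in $H$. The payment is then doubled when $vp\notin G$, an independent event of probability $1/2$. Different nodes $q$ correspond to different walls. Hence the expected payment to $v$ is at least
\[
F=\sum_{q\text{ not the root}}\omega_q(1-2^{-s_q}),
\]
where $\omega_q=1$ if $q$ is an only child and $\omega_q=3/2$ otherwise.

We claim that $F\ge f(k):=k-2+2^{1-k}$. This is clear for $k\le1$, and we continue by induction. If the root has one child, then $F\ge f(k-1)+1-2^{1-k}=f(k)$. If it has two subtrees, of sizes $i$ and $j$, then
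\[
F\ge f(i)+f(j)+\tfrac32(2-2^{-i}-2^{-j})=k-2+\tfrac12(2^{-i}+2^{-j})\ge f(k).
\]

Write $\deg^+v$ and $\deg^-v$ for the numbers of right and left edges of $v$. Then $f(k)=2\,\E(\deg^+v\mid H)-2+2\Pr(\deg^+v=0\mid H)$. Averaging over $H$ and summing over $v$ gives
\[
2\sum_{v\in R}\E\deg^+v-2n+2\,\E\nu^+\le2n+2\,\E\nu^- .
\]
The mirror argument, in which only points of $R$ can pay, gives the same inequality with the superscripts $+$ and $-$ exchanged. Adding the two proves the lemma.
\end{proof}

\subsection{Integration}\label{ssec:int}

For $0\le\lambda\le1$, define
\[
\Phi(\lambda)=3\log(1+\lambda)+\sqrt\lambda\,\Bigl(\frac{11}4+\frac{7\pi}8-\frac72\arctan\sqrt\lambda\Bigr).
\]
A direct computation shows that
\begin{equation}\label{eq:ode}
\Phi(0)=0,\qquad
\Phi(\lambda)=2\lambda\Phi'(\lambda)+\delta(\lambda)\quad(0<\lambda<1),\qquad
\Phi(1)=4+\delta(1).
\end{equation}

\begin{lemma}\label{le:Z}
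For every $R\subseteq S$ and every $0\le\lambda\le1$, we have $\log Z_R(\lambda)\le|R|\,\Phi(\lambda)$.
\end{lemma}
\begin{proof}
We use induction on $n=|R|$, starting from $Z_\emptyset=1$. The function $\log Z_R-n\Phi$ is continuous on $[0,1]$ and vanishes at $0$. Suppose that its maximum is positive, and that it is attained at $\lambda>0$.

If $\lambda<1$, the derivative vanishes there, so by \eqref{eq:basic} some $v\in R$ has $\E\deg v\le2\lambda\Phi'(\lambda)$. If $\lambda=1$, then by Lemma \ref{le:avg} some $v\in R$ has $\E\deg v\le4$. In both cases $\E\deg v+\delta(\lambda)\le\Phi(\lambda)$, by \eqref{eq:ode}. Lemma \ref{le:deg} and the induction hypothesis now give
\[
\log Z_R(\lambda)\le\log Z_{R\setminus\{v\}}(\lambda)+\Phi(\lambda)\le n\Phi(\lambda),
\]
a contradiction.
\end{proof}

\begin{theorem}\label{th:main}
Every set $S$ of $N$ points satisfies $\scy(S)\le2\cdot15.93^N$.
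\end{theorem}
\begin{proof}
Take $\lambda=0.18^2=0.0324$. Then $\Phi(\lambda)<0.9733$, and the constants of Lemma \ref{le:relax} satisfy $\alpha<2.0896$ and $0.12059<\beta<1$. Every path system in \eqref{eq:half} has $\beta^{|B|-N/2}\ge1$. Hence, by Lemmas \ref{le:relax} and \ref{le:Z},
\[
\scy(S)\le2\beta^{-N/2}\sum_B\beta^{|B|}\tau^{k(B)}
\le2\Bigl(\frac{\alpha\,e^{\Phi(\lambda)}}{\sqrt\beta}\Bigr)^N
\le2\Bigl(\frac{2.0896\cdot2.6467}{0.34726}\Bigr)^N
\le2\cdot15.93^N. \qedhere
\]
\end{proof}

\end{document}
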